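# Toric contact manifolds with torsion first Chern class are determined by their contact structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two good toric contact manifolds with torsion first Chern class are contactomorphic only if they are equivariantly contactomorphic. This holds in every dimension and for every fundamental group. Consequently, contactomorphic toric Sasaki–Einstein manifolds are isometric, and a monotone symplectic manifold has at most one toric structure. The manifolds $Y^{p,q}$ are pairwise non-contactomorphic, contrary to a theorem stated by Boyer and Pati.

## 1. Introduction

Let $N\cong\mathbb Z^n$, $n\ge2$. A strictly convex, $n$-dimensional rational polyhedral cone $\sigma\subset N_{\mathbb R}$ is *good* if each proper face is generated by part of a basis of $N$. It determines a closed toric contact manifold $M_\sigma$ of dimension $2n-1$, whose moment cone is dual to $\sigma$ [Le1]. The $d$ rays of $\sigma$ determine invariant submanifolds of codimension two, with classes $\chi_1,\dots,\chi_d\in H^2(M_\sigma;\mathbb Z)$. The first Chern class of the contact structure is $\sum\chi_i$.

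The *equivalence problem* of Boyer and Pati [BP] asks when different toric contact manifolds are contactomorphic. We solve it whenever $c_1$ is torsion.

**Theorem A.** *Let $M=M_\sigma$ and $M'=M_{\sigma'}$ have torsion first Chern class, and let $\varphi:M\to M'$ be a coorientation-preserving contactomorphism. Then $d=d'$ and, after renumbering, $\varphi^*\chi_i'=\chi_i$ for all $i$. Hence $(N,\sigma)\cong(N',\sigma')$, and some equivariant contactomorphism induces the same map on $H^2$ as $\varphi$.*

Equivariance is understood up to an isomorphism of tori. Complex conjugation reverses the coorientation of $M_\sigma$, so the coorientation hypothesis does not affect the classification.

**Corollary B.**

1. *The toric contact structures on $S^2\times S^3$ with $c_1=0$ are the reductions of $S^7$ with weights $(p_1,p_2,-p_3,-p_4)$, where $p_1+p_2=p_3+p_4$. Two of them are contactomorphic exactly when the weights agree up to order and overall sign. In particular, $Y^{p,q}\cong Y^{p',q'}$ if and only if $(p,q)=(p',q')$.*
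2. *Contactomorphic compact toric Sasaki–Einstein manifolds are isometric.*
3. *Isolated $\mathbb Q$-Gorenstein toric singularities with contactomorphic links are isomorphic.*
4. *If $n\ge3$ and $c_1$ is torsion, the contactomorphism group of $M_\sigma$ has exactly one conjugacy class of $n$-tori.*
5. *A closed monotone symplectic manifold has at most one toric structure, up to equivariant symplectomorphism.*

**Previous results.** Abreu and Macarini [AM] and Boyer and Pati [BP] used contact homology to distinguish infinitely many toric contact structures on $S^2\times S^3$. Abreu, Macarini and Moreira [AMM2] computed the contact Betti numbers from the Ehrhart quasi-polynomial of the toric diagram. Abreu, Macarini and Rocha-Neves [AMR] found special families determined by these numbers, and showed that in general the numbers do not determine the diagram. For $Y^{p,q}$ they detect only $p$. Lens spaces of prime order were treated in [AMM1].

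Part 5 answers a question of McDuff [Mc]. It was known for Fano Bott manifolds and in Picard number two [CLMP], and in complex dimension at most four or for large Picard number [HKM].

The hypothesis on $c_1$ cannot be dropped, by Lerman's examples [Le2]. We do not classify the structures with non-torsion $c_1$.

**A correction.** Theorem 3 of [BP], repeated as [Bo, Theorem 6.10], asserts that $Y^{p,q}\cong Y^{p,q'}$ for all $q,q'$. Its proof requires a symplectomorphism between Hirzebruch surfaces $S_m$ and $S_{m'}$, $m\ne m'$, which matches their two branch divisors. These divisors have self-intersections $\pm m$ and $\pm m'$, so no such map exists. Corollary B(1) shows that the assertion itself is false.

**Method.** We lift both torus actions to the vector space of which $M'$ is a reduction. Finite-dimensional Morse theory then gives one module with two presentations. The presentation from $M'$ is a hypergeometric system. The one from $M$ is a hypergeometric system with unknown correction terms, which we show must vanish. The weights $\chi_i$ can then be read off from the module.

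Generating functions with toric Lagrange multipliers are due to Givental [Gi1]; see also Tervil [Te]. The use of loop rotation to produce hypergeometric systems is also Givental's [Gi2]. Our classes $S_b$ are analogues of Seidel's elements [Se]. No holomorphic curves are used.

## 2. Two actions on one vector space

Write $\mathbf e(t)=\exp(2\pi\sqrt{-1}\,t)$, applied coordinatewise to vectors. Let $\nu_1,\dots,\nu_d$ be the primitive ray generators of $\sigma$, and let $\sigma^\circ$ be its interior. For $a\in\mathbb R^d$ put
$$\bar a=\sum a_i\nu_i,\qquad \operatorname{ht}a=\sum a_i .$$
Let $\hat K$ be the kernel of the induced map $\mathbb R^d/\mathbb Z^d\to N_{\mathbb R}/N$. Let $K$ be its identity component, $\mathfrak k=\{a:\bar a=0\}$ its Lie algebra, and $L=\mathfrak k\cap\mathbb Z^d$. Write $D_i\in\mathfrak k^*$ for the $i$-th coordinate. The group $\hat K$ acts on $V=\mathbb C^d$ with moment map $\mu=\sum|z_i|^2D_i$. Put $Z=\mu^{-1}(0)\setminus\{0\}$.

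We use the following standard facts about the reduction construction of [Le1].

**(T1)** The action of $\hat K$ on $Z$ is free, and $Z/\hat K$ is the symplectization of $M$. The space $Z$ is 2-connected, being homotopy equivalent to a complement of coordinate subspaces of complex codimension at least two. Thus $H^1(M;\mathbb Z)=0$ and $H^2(M;\mathbb Z)=\operatorname{Hom}(\hat K,S^1)$. The $\chi_i$ are the coordinate characters.

**(T2)** Call $I\subset\{1,\dots,d\}$ a *face* if the $\nu_i$, $i\in I$, generate a proper face $\sigma_I$. The set $Z_I=\{z\in Z:z_i=0\text{ for }i\in I\}$ is nonempty exactly when $I$ is a face. It is then connected and cut out transversally.

**(T3)** The cohomology $H_K^*(Z;\mathbb Q)$ has Euler characteristic zero, and its even part is generated by the $D_i$. Indeed, it is the cohomology of the universal cover of $M$. This is a circle orbibundle over a projective toric orbifold, so the Gysin sequence applies.

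The torsion hypothesis says that $\sum D_i=0$. So $\operatorname{ht}$ descends to $N_{\mathbb R}$, and it is positive on $\sigma\setminus\{0\}$. If $K\ne1$, every $D_i$ is nonzero, since otherwise $K$ would fix a point of $Z$.

Use primes for the data of $M'$, and identify $\hat K'$ with $\hat K$ by $\varphi^*$. In particular $d=n+\dim K=d'$.

**Lemma 2.1.** *There is a $\hat K$-equivariant symplectomorphism $\psi$, commuting with dilations, between conical neighbourhoods of $Z$ and $Z'$. There are $\hat K$-invariant functions $h_1,\dots,h_d\ge0$ on $V'$, homogeneous of degree two and smooth off $0$, such that*
$$h_i\circ\psi=|z_i|^2\ \text{ near }Z,\qquad \sum h_iD_i=\mu',\qquad \sum h_i>0\ \text{ off }0.$$

*Proof.* Since $H^1(M;\mathbb Z)=0$, a principal $\hat K$-bundle on $M$ is determined by the Chern classes of its associated line bundles. So the symplectization of $\varphi$ lifts to a homogeneous equivariant diffeomorphism $Z\to Z'$ preserving Liouville forms. The coisotropic neighbourhood theorem extends it to $\psi$. All choices in Moser's argument can be made equivariant for the proper action of $\hat K\times\mathbb R_{>0}$. Then $\psi$ preserves Liouville forms, and so $\mu'\circ\psi=\mu$.

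Choose a linear right inverse $(l_1,\dots,l_d)$ of the map $\mathbb R^d\to\mathfrak k^*$, $e_i\mapsto D_i$. For large $C$, the functions $l_i(\mu')+C\|z\|^2$ are positive off $0$ and satisfy the middle identity. Patch them to $|z_i|^2\circ\psi^{-1}$ with one invariant cutoff function of degree zero. ∎

Put $H_a=\sum a_ih_i$, and let $\phi_a^t$ be its flow. The flow preserves $\mu'$, and near $Z'$ it is conjugate by $\psi$ to $\mathbf e(-ta)$. For $\lambda\in\mathfrak k$,
$$H_{a+\lambda}=H_a+\langle\mu',\lambda\rangle,\qquad \phi^t_{a+\lambda}=\mathbf e(-t\lambda)\,\phi_a^t,\tag{2.1}$$
where $\mathbf e(-t\lambda)\in K$ acts on $V'$. Away from $Z'$ the different flows need not commute.

## 3. Generating function homology

All homology is rational. For a torus $G$ and a finite-dimensional $G$-pair, put
$$H_i^G(X,A)=H_{i+\dim(E/G)}(X\times_GE,\ A\times_GE),$$
where $E$ is a product of odd spheres of large dimension with the standard free action. By the Gysin sequence this is independent of $E$. It is an $H^*(BG)$-module which vanishes above the dimension of $X$. It has the usual exact sequences, excision, Thom isomorphisms, cross products and restrictions to subtori. For a closed oriented manifold, $H_i^G(C)=H_G^{\dim C-i}(C)$.

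### The reduced action

Fix $g\in\hat K$ of finite order, and consider $H^1$ paths $z:[0,1]\to V'$ with $z(1)=gz(0)$. A *mode* is a complex line spanned by $\mathbf e(kt)e_j$, where $\mathbf e(k)=\chi_j'(g)$. Let $H_t$ be a $K$-invariant Hamiltonian, homogeneous of degree two, with Lipschitz gradient. Set
$$\mathcal A(z)=\sum_{j,k}k\,|z_{j,k}|^2+\int_0^1H_t(z(t))\,dt .$$
Its critical points are the Hamiltonian trajectories satisfying the boundary condition. We call them *orbits*.

Let $W$ be a finite sum of modes containing all those with $|k|$ below a large bound. On the remaining modes $\mathcal A$ is uniformly convex for $k>0$ and uniformly concave for $k<0$. Saddle point reduction [AZ] gives
$$F_W(x)=\max_{y_-}\min_{y_+}\mathcal A(x+y_-+y_+),\qquad x\in W.$$
The function $F=F_W$ has these standard properties.

- It is $C^1$, homogeneous of degree two, monotone in $H$ and additive under direct sums. It inherits the symmetries of $\mathcal A$.
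- Its critical points correspond to orbits. Its derivative in a parameter $s$ is $\int\partial_sH_t(z(t))\,dt$, where $z$ is the saddle point.
- If $H$ is smooth near an orbit, then $F$ is smooth near the critical point. Its Hessian there is the reduced action of the linearized flow.

Let $\Lambda_g'=\{b\in\mathbb R^d:\mathbf e(-b_j)=\chi_j'(g)\}$. For $b\in\Lambda'_g$, let $W^b\subset W$ be the sum of the modes with $k\le-b_j$. The number
$$w=\dim_{\mathbb R}W^b+2\operatorname{ht}b$$
is independent of $b$ when $W$ is large.

For a family of Hamiltonians with convex parameter space $\Omega$, define
$$\mathcal H^j=\varinjlim_{\Omega_0}H^G_{w-j}\bigl(\Omega_0\times W,\ \{F_W<0\}\bigr).$$
Here $\Omega_0$ runs through an exhaustion by bounded convex sets, and $W$ is large for $\Omega_0$.

This is independent of $W$. If we add a positive mode, projection is a homotopy equivalence of pairs, by convexity. If we add a negative mode, with coordinate $y$, then for large $C$ the inclusion
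$$\{F_W(x)<0\}\cup\{|y|>C\|x\|\}\ \subset\ \{F_{W\oplus\mathbb C}<0\}$$
is a weak equivalence, by concavity. Now apply the Thom isomorphism. These identifications commute with each other, with cross products, and with the inclusions obtained by decreasing $H$.

The same definitions apply to $V'\oplus V'$ with boundary condition $(g,1)$, adding the two values of $w$.

**Localization.** Suppose $K\ne1$. The Euler class of $W$ is nonzero, and it annihilates the homology of every invariant subset of $\Omega_0\times(W\setminus0)$. Hence over the fraction field of $H^*(BG)$, each group $\mathcal H$ becomes a line. This line is spanned by the *point class*, the class of a point of $\Omega_0\times\{0\}$.

**Lemma 3.1.** *Let $\Omega=\mathfrak a\times\Sigma$ with coordinates $(\lambda,s)$, where $\mathfrak a$ is an affine space over $\mathfrak k$. Suppose that for each compact $\Sigma_0\subset\Sigma$ there is $C$ with*
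$$\|\partial_sF\|<C\|\partial_\lambda F\|$$
*at all nonzero orbits over $\mathfrak a\times\Sigma_0$. Then the inclusion of any slice $\mathfrak a\times\{s_0\}$ induces an isomorphism on $\mathcal H$.*

*Proof.* Take $\Sigma_0\ni s_0$ convex and contract it linearly to $s_0$. We lift this motion to $(\lambda,x)$, with $\|x\|=1$, so that $F$ strictly decreases along $\{F=0\}$. Where $d_xF\ne0$, move only $x$. At an orbit, move $\lambda$ with speed bounded in terms of $C$ and $\Sigma_0$. Patch these choices and average over $G$.

The flow preserves the slice and deforms $\{F<0\}$ into it. It moves $\lambda$ by a distance bounded independently of $W$ and $\Omega_0$. Hence the relative homology vanishes in the direct limit. ∎

### The groups $\mathcal H_g(\xi)$

For $\xi\in N_{\mathbb R}$, let $\mathcal H_g(\xi)$ be the homology of the family $H_a$, $a\in\mathfrak a_\xi=\{a:\bar a=\xi\}$. We use either $G=K$ or $G=K\times S^1$, where $S^1=\mathbb R/\operatorname{ord}(g)\mathbb Z$ acts by time translation. Normalize $\hbar\in H^2(BS^1)$ so that the mode $(j,k)$ has weight $D_j'+k\hbar$. When $G=K$, read $\hbar=0$.

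If $\xi-\eta\in\sigma$, choose $s\ge0$ with $\bar s=\xi-\eta$. The translation $a\mapsto a-s$ decreases $H_a$ and gives a *continuation map* $\mathcal H_g(\xi)\to\mathcal H_g(\eta)$. It is independent of $s$, because the choices form a convex set.

For $\beta\in L$, the map $(a,z(t))\mapsto(a+\beta,\mathbf e(-t\beta)z(t))$ preserves $\mathcal A$. It induces an operator $T^\beta$, which has degree zero because $\sum D'_j=0$. Thus $R=\mathbb Q[L]$ acts, compatibly with continuation. For $f(u,\hbar)\in H^*(BG)$, viewed as a polynomial in $u\in\mathfrak k$ and $\hbar$,
$$T^\beta f(u,\hbar)=f(u-\hbar\beta,\hbar)\,T^\beta.\tag{3.1}$$

## 4. Wall crossing

Put $\Lambda_g=\{b\in\mathbb R^d:\mathbf e(-b_i)=\chi_i(g)\}$, a coset of $\mathbb Z^d$, and let $N_g$ be its image in $N_{\mathbb R}$. For $a\in\mathbb R^d$, let $\lceil a\rceil$ be the least element of $\Lambda_g$ that is coordinatewise at least $a$. Put $I(a)=\{i:a_i\ne\lceil a\rceil_i\}$.

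Call $a$ *critical* if $I(a)$ is a face. The images $\bar a$ of the critical points $a$ fill a locally finite family of hyperplanes parallel to the facets of $\sigma$. We call these *walls*. Goodness of $\sigma$ has two consequences:

- Two critical elements of $\mathfrak a_\xi$ with the same $I(a)$ differ by an element of $L$.
- If $\xi\in N_g$, all critical elements of $\mathfrak a_\xi$ lie in $\Lambda_g$.

**Lemma 4.1.**

*(a) The critical set of $F$ on $\mathfrak a_\xi\times(W\setminus0)$ is the disjoint union of manifolds $C_a\cong Z_{I(a)}$, for $a$ critical. They are Morse–Bott and lie in $\{F=0\}$. The negative disc bundle $\mathcal N_a$ of $C_a$ is an orientable manifold of dimension $w-2\operatorname{ht}\lceil a\rceil$.*

*(b) Let $b\in\Lambda_g$, let $s\in[0,1]^d$ have support a face $J$, and put $a=b-s$. Translation by $-s$ identifies $Z_J\subset C_b$ with $Z_J\subset C_a$. It carries the normal bundle of $Z_J$ in $\mathcal N_b$ to a maximal negative subbundle for the Hessian.*

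*Proof.* At an orbit, $\partial_\lambda F=\mu'(z(0))$. So the critical points are the orbits $\psi(\mathbf e(-ta)z)$ with $z\in Z_{I(a)}$. Homogeneity gives $F=0$ there.

The kernel of the Hessian in $x$ alone is $\{z_i=0,\ i\in I(a)\}\subset V$. On it the mixed derivative with $\lambda$ is $d\mu$, which is surjective because $K$ acts freely. So the full Hessian has kernel $TC_a$. It also has the same index plus nullity as the Hessian in $x$.

Suppose first that $a=b\in\Lambda_g$. The linearized flow is the symplectic path
$$d\psi(\mathbf e(-tb)z)\ \mathbf e(-tb)\ d\psi(z)^{-1}$$
from $1$ to $g$. Deforming $d\psi$ to its unitary part $U$ fixes the endpoints. Since $Z$ is simply connected, $\det U=\mathbf e(\vartheta)$ for a real function $\vartheta$ on $Z$. By equivariance $\vartheta(gz)-\vartheta(z)$ is constant, and the constant is zero because $g$ has finite order.

The determinant of the unitary path therefore winds by $-\operatorname{ht}b$. So the path is homotopic, with fixed endpoints, to $\mathbf e(-tb')$ for some $b'\in\Lambda_g'$ with $\operatorname{ht}b'=\operatorname{ht}b$. The nullity, and hence the index, is constant in this homotopy. Thus index plus nullity equals $\dim W^{b'}=w-2\operatorname{ht}b$.

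Now take $b,s,J$ as in (b). A point of $Z_J$ is critical, with value zero, for all parameters $b-\theta s$, $0\le\theta\le1$. Its Hessian $B_\theta$ is nonincreasing in $\theta$. If all $s_i<1$, the nullity is constant for $\theta>0$. Monotonicity and lower semicontinuity then show that the positive index is constant on $[0,1]$. This proves the dimension formula for every critical $a$.

On $T\mathcal N_b$, the form $B_0$ is nonpositive with kernel $TC_b$. On $C_b$ we have $\partial_\theta F|_{\theta=0}=-\sum s_i|z_i|^2$. Hence $B_1$ is negative definite on $T\mathcal N_b/TZ_J$. By the dimension formula the rank of this bundle is the index at $a$, which proves (b). Finally, $\mathcal N_b$ is orientable because $Z$ is simply connected, and (b) gives orientability in general. ∎

**Lemma 4.2.** *Let $\rho\in\sigma^\circ$, and suppose $\xi-s\rho$ lies on no wall for $0<s\le\epsilon$. There is a long exact sequence*
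$$\cdots\to\mathcal H_g^j(\xi)\to\mathcal H_g^j(\xi-\epsilon\rho)\to\bigoplus_{a\in\mathfrak a_\xi\ \mathrm{critical}}H_G^{\,j-2\operatorname{ht}\lceil a\rceil}(C_a)\to\mathcal H_g^{j+1}(\xi)\to\cdots$$

*Proof.* Write $\rho=\bar v$ with all $v_i>0$. On $\mathfrak a_\xi\times\{\|x\|=1\}$, the function $F(a-sv,x)$ has negative $s$-derivative. Its vanishing defines a $C^1$ function $s=\tau(a,x)$ on the region between the two sublevel sets. The critical set of $\tau$ there is $C=\bigcup C_a$. It is Morse–Bott and lies at level $0$.

Choose an $L$-invariant family of small disjoint balls around the critical $a$. Outside these balls, orbits satisfy $\|\mu'(z(0))\|\ge c\|z(0)\|^2$ for a fixed $c>0$. This follows by compactness, since by (2.1) the time-one map is $L$-periodic in $a$.

As in Lemma 3.1, we can therefore choose an invariant descending pseudo-gradient with $\|\dot a\|\le c'|\dot\tau|$ outside the balls. Take it linear in equivariant Morse–Bott coordinates [Wa] near $C$, and cut it off just below level $0$. Its trajectories move $a$ by a uniformly bounded distance.

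With $A=\{F<0\}$, the usual Morse deformation now shows that $A\cup C\subset\{F(a-\epsilon v,x)<0\}$ is a homology isomorphism in the direct limit. By excision,
$$H^G(A\cup C,A)=\bigoplus_a H^G(\mathcal N_a,\mathcal N_a\setminus C_a).$$
Apply the sequence of the triple, the Thom isomorphism, and Poincaré duality on $C_a/\mathbb R_{>0}$. ∎

Write $\mathcal H_g(\xi^-)=\mathcal H_g(\xi-\epsilon\rho)$ for small $\epsilon>0$. By Lemma 4.2 and interleaving, this is independent of $\epsilon$ and $\rho$. We call the map to the direct sum the *symbol*. Also $\mathcal H_g(\xi+\epsilon\rho)\cong\mathcal H_g(\xi)$ for small $\epsilon$, since the open sublevel set at $\xi$ is the increasing union of those at $\xi+\epsilon\rho$.

**Lemma 4.3.** *For fixed $j$, we have $\mathcal H_g^j(\xi+s\rho)=0$ for large $s$. Moreover $\mathcal H_g^j(\xi)=0$ if $j<2\operatorname{ht}\eta$ for all $\eta\in N_g\cap(\xi+\sigma^\circ)$.*

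*Proof.* First consider the quadratic family $c\|z\|^2+\langle\mu',\lambda\rangle$. Here
$$F=\sum\kappa_{j,k}|x_{j,k}|^2,\qquad \kappa_{j,k}=k+c+D'_j(\lambda).$$
For each $\lambda$ the index is at most $w-2dc$. Multiply $x_{j,k}$ by $\bigl(1-t+t\max(0,-\kappa_{j,k})\bigr)^{1/2}$, for $0\le t\le1$. This deforms the pair into a semialgebraic pair of dimension at most $w-2dc+\dim K$. So this family has $\mathcal H^j=0$ for large $c$.

By Lemma 4.2, the maps $\mathcal H_g^j(\xi+s'\rho)\to\mathcal H_g^j(\xi+s\rho)$ are isomorphisms for $s'>s\gg0$. For $s'\gg c\gg s$ they factor through the quadratic family. This proves the first claim. The second follows by descending the ray, since each critical $a$ met with $s>0$ has $\overline{\lceil a\rceil}\in N_g\cap(\xi+\sigma^\circ)$. ∎

For $b\in\Lambda_g$, it follows that $\mathcal H_g(\bar b)$ vanishes in degrees below $2\operatorname{ht}b+2$. So the symbol is an isomorphism in degree $2\operatorname{ht}b$. Define
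$$S_b\in\mathcal H_g^{2\operatorname{ht}b}(\bar b^{\,-})$$
to be the class with symbol $1$ at $b$ and $0$ elsewhere. Its sign depends on a choice of orientation. We have $T^\beta S_b=\pm S_{b+\beta}$, so $S_b$ freely generates this degree over $R$. Restriction from $K\times S^1$ to $K$ preserves $S_b$. We keep the name $S_b$ for its images under continuation.

**Lemma 4.4.** *For $b,s,J,a$ as in Lemma 4.1(b), the class $S_b\in\mathcal H_g(\bar a^{\,-})$ has symbol*
$$\pm\prod_{i:\,s_i=1}(D_i-a_i\hbar)$$
*at $a$, and symbol zero elsewhere.*

*Proof.* Use the notation of Lemma 4.2 at $\bar b$. The other symbols of $S_b$ vanish, so it lifts to homology relative to $A\cup C_b$. The boundary of the lift, modulo $A$, is the fundamental class of $(\mathcal N_b,\mathcal N_b\setminus C_b)$.

Translation by $-s$ sends $A\cup(C_b\setminus Z_J)$ into the open sublevel set at $\bar a$. So the new symbol is the image of the fundamental class of $(\mathcal N_b,\mathcal N_b\setminus Z_J)$. By Lemma 4.1(b), the Thom class of $\mathcal N_a$ pulls back to the Thom class of $Z_J\subset\mathcal N_b$. The symbol is therefore Poincaré dual to $\pm Z_J\subset C_a$. This submanifold is cut out by the coordinates $z_i$ with $s_i=1$, which have weights $D_i-a_i\hbar$. ∎

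Consider a ray $\xi+s\rho$, $s>0$, with $\rho\in\sigma^\circ$ generic. At each wall crossing $\eta$, the critical $a$ form one $L$-orbit, and $I=I(a)$ is a facet. Call the points $b=\lceil a\rceil$ the *corners* of the ray. They satisfy
$$N_g\cap(\eta+\partial\sigma)=\bar b+\sum_{i\in I}\mathbb Z_{\ge0}\nu_i\ \subset\ \eta+\operatorname{relint}\sigma_I.\tag{4.1}$$
These sets partition $N_g\cap(\xi+\sigma^\circ)$. In particular, each point of least height in $N_g\cap(\xi+\sigma^\circ)$ is the image of a corner.

**Lemma 4.5.** *Let $\mathcal M=\{m\in\mathbb Z^d:\operatorname{ht}m=1,\ \bar m\in\sigma^\circ\}$.*

*(a) The classes $S_{b+m}$, $m\in\mathcal M$, form a $\mathbb Q$-basis of $\mathcal H_g^{2\operatorname{ht}b+2}(\bar b)$. This group injects into $\mathcal H_g(\bar b^{\,-})$.*

*(b) For $G=K\times S^1$, the classes $S_b$, with $b$ a corner of a generic ray from $0$, form a $\mathbb Q$-basis of $\mathcal H_g(0)$.*

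*Proof.* Descend the ray, starting where Lemma 4.3 gives vanishing in the degree considered. At each crossing, Lemma 4.4 shows that the corner classes map to a basis of $\bigoplus_aH_G^0(C_a)$.

In (a), the relative groups vanish in degree $2\operatorname{ht}b+1$. In the next degree they consist of the $H^0$ terms for the corners of height $\operatorname{ht}b+1$. This gives the basis. Injectivity holds because $H_G^1(Z)=0$.

In (b), $C_a/(K\times\mathbb R_{>0})$ is a circle. Time translation rotates it nontrivially, because $\eta\in\sigma^\circ$ is not in the span of $\sigma_I$. So $H_G^*(C_a)=\mathbb Q$. Every symbol map is then onto, and all the sequences are short exact. ∎

## 5. A recursion with constant coefficients

Assume $K\ne1$ in Sections 5 and 6.

By Lemma 4.4, the classes $(D_i-b_i\hbar)S_b$ and $S_{b+e_i}$ have the same symbol at $\bar b$, up to sign. By Lemma 4.5(a), there is a unique relation
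$$(D_i-b_i\hbar)S_b=\varepsilon_i(b)\,S_{b+e_i}+\sum_{m\in\mathcal M}c_{i,m}(b)\,S_{b+m}\tag{5.1}$$
in $\mathcal H_g(\bar b^{\,-})$. Here $\varepsilon_i(b)=\pm1$, and the sum is finite with rational coefficients. The coefficients are the same for both choices of $G$. We use a product to remove their dependence on $b$.

**Lemma 5.1.** *For $G=K$ there are $H^*(BK)$-bilinear products*
$$\mathcal H^j_g(\xi^-)\otimes\mathcal H^{j'}_1(\eta^-)\to\mathcal H^{j+j'}_g((\xi+\eta)^-)$$
*commuting with continuation. The product of two classes that are not $H^*(BK)$-torsion is nonzero.*

*Proof.* After subtracting $\epsilon\rho$ from $\xi$ and $\eta$, we may assume that $\xi$, $\eta$ and $\xi+\eta$ avoid their respective walls. Choose functions $\alpha,\alpha'\ge0$ of integral one, supported in $(0,\frac12)$ and $(\frac12,1)$. Lemma 3.1, applied to $(1-s+s\alpha(t))H_a$, lets us replace $H_a$ by $\alpha(t)H_a$.

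For two of our functions $F$ and $F'$, the inclusion
$$\{F+F'<0\}\subset\{F<0\}\cup\{F'<0\}$$
is a homotopy equivalence. To see this, multiply $x$ by $(1-t+t\max(0,-F))^{1/2}$, and similarly $x'$. So the cross product takes values in the homology of the family
$$\alpha(t)\bigl(H_a(z)+H_{a'}(z')\bigr),\qquad (a,a')\in\mathfrak a_\xi\times\mathfrak a_\eta,$$
on $V'\oplus V'$.

Now consider the Hamiltonians
$$\alpha(t)\bigl(H_{a+sa'}(z)+H_{(1-s)a'}(z')\bigr)-\tfrac12\alpha'(t)\,\|z\sin\theta-z'\cos\theta\|^2 .$$
The last term generates the reflection with $(-1)$-eigenspace $(\sin\theta,-\cos\theta)\otimes V'$. For $\theta=\pi/4$ this reflection swaps the two factors. Monotonicity gives a map from the previous family to the one with $(s,\theta)=(0,\pi/4)$. We then make two homotopies.

1. Increase $s$ to $1$, with $\theta=\pi/4$. The initial point of an orbit satisfies $z'=\phi^1_{a+sa'}z$ and $gz=\phi^1_{(1-s)a'}z'$.
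2. Decrease $\theta$ to $0$, with $s=1$. For an orbit, $(\phi^1_{a+a'}z-gz,\,0)$ lies in the $(-1)$-eigenspace. So $\phi^1_{a+a'}z=gz$, and then $z'=(\tan\theta)\,gz$.

In both cases a nonzero orbit has $z\ne0$. Suppose $\mu'(z)=0$. The flows commute on $Z'$, so $\phi^1_{a+a'}z=gz$ and $\xi+\eta$ lies on a wall, a contradiction.

Thus the derivative of $F$ along $\mathfrak a_\xi$, which is $\mu'(z)$, does not vanish at nonzero orbits. By (2.1) and compactness of $K$, its norm is at least $c\|(z,z')\|^2$. The derivatives in $a',s,\theta$ are at most $C\|(z,z')\|^2$. Both bounds are uniform in $a$ and locally uniform in $(a',s,\theta)$. Lemma 3.1, with $a'$ included in $\Sigma$, shows that both homotopies induce isomorphisms.

At the end the function is $F_{a+a'}(x)+q(x')$. The quadratic form $q$ is nondegenerate, with the index of $\sum(k-\frac12)|x'_{j,k}|^2$. This index is the value of $w$ for the second factor. Remove $q$ by the Thom isomorphism, and push forward by $(a,a')\mapsto a+a'$. This defines the product, and degrees add.

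All the families used are monotone in $a$ and $a'$, so every step commutes with continuation. After localization, every step sends the point class to a nonzero multiple of the point class. This proves the last assertion. ∎

**Proposition 5.2.** *The signs of the $S_b$ can be chosen so that all $\varepsilon_i(b)=1$. The coefficients $c_{i,m}(b)=c_{i,m}$ are then independent of $b$ and $g$. For each $g$, we have $T^\beta S_b=\varepsilon(\beta)S_{b+\beta}$ for a character $\varepsilon:L\to\{\pm1\}$.*

*Proof.* Work with $G=K$. For $b\in\Lambda_g$ and $b'\in\Lambda_1$, write
$$S_b\cdot S_{b'}=r(b,b')\,S_{b+b'},\qquad r(b,b')\in R.$$
By Lemma 4.5(b) and restriction to $K$, the point class is a combination of classes $S_b$. So for each $g$ some $S_b$ is non-torsion, and $r$ is not identically zero.

Put $e=b+b'$. Multiply (5.1) for either factor by the other factor, and take symbols. Since $D_i\ne0$ in $H^2_K(Z)$, we get
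$$\varepsilon_i(b)\,r(b+e_i,b')=\varepsilon_i(e)\,r(b,b')=\varepsilon_i(b')\,r(b,b'+e_i).$$
Hence $r$ never vanishes. Computing $r(b+e_i,b'+e_j)$ in the two possible orders gives
$$\varepsilon_i(e)\,\varepsilon_j(e+e_i)=\varepsilon_j(e)\,\varepsilon_i(e+e_j).$$
So the signs form a cocycle on the cubical lattice $\Lambda_g$, and changing the signs of the $S_b$ removes them. Do this for $\Lambda_1$ and $\Lambda_g$. Then $r$ is a nonzero constant.

Multiplying (5.1) for $b'$ by $S_b$ now gives
$$r\sum_m\bigl(c_{i,m}(b+b')-c_{i,m}(b')\bigr)S_{b+b'+m}=0 .$$
By Lemma 4.5(a), these classes are a $\mathbb Q$-basis of a free $R$-module. Thus $c_{i,m}(b+b')=c_{i,m}(b')$ for all $b$ and $b'$.

Finally, applying $T^\beta$ to (5.1) shows that the sign in $T^\beta S_b=\pm S_{b+\beta}$ is the same at $b$ and $b+e_i$. ∎

Everything so far also applies to the identity map of $M'$, with $h_j=|z_j|^2$. Denote the resulting objects by primes. Then $S'_b$ is the fundamental class of $\{b\}\times W^b$. Indeed, displace $\lambda$ by a small negative multiple of $\partial_\lambda F/\|x\|^2$. This makes $F\le0$ on $W^b\setminus0$, with a nondegenerate maximum exactly along $C_b$.

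Since $W^{b+e_j}$ is a complex hyperplane in $W^b$,
$$S'_{b+e_j}=(D'_j-b_j\hbar)\,S'_b.\tag{5.2}$$
By (2.1), $\mathcal H_g(0)=\mathcal H'_g(0)$. By interleaving, $\mathcal H_g(0^-)=\mathcal H'_g(0^-)$.

## 6. The correction terms vanish

**Proposition 6.1.** *All $c_{i,m}$ are zero.*

Take $g=1$ and $G=K\times S^1$. Let $\mathcal E$ be the even part of $\mathcal H_1(0^-)$, and let $\mathbb F$ be the fraction field of $R$.

Let $Q$ be the $\mathbb Q[\hbar]$-span of the Laurent monomials $y^b$, $b\in\mathbb Z^d$, with $\bar b\in\sigma$. Let $Q^\circ$ be the span of those with $\bar b\in\sigma^\circ$. Let $T^\beta$ act as multiplication by $\varepsilon(\beta)y^\beta$. Put
$$\theta_i=y_i\frac{\partial}{\partial y_i},\qquad X_i=y_i+\sum_mc_{i,m}y^m,\qquad\nabla_i=\hbar\theta_i+X_i .$$
The assignment $y^b\mapsto S_b$ defines $R[\hbar]$-linear maps $S:Q\to\mathcal E$ and $S:Q^\circ\to\mathcal H_1(0)$. By Proposition 5.2, they satisfy $S\nabla_i=D_iS$.

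For $\ell\in N_{\mathbb Q}^*$, put $\nabla_\ell=\sum\ell(\nu_i)\nabla_i$ and $X_\ell=\sum\ell(\nu_i)X_i$. The operators $\nabla_\ell$ are $R[\hbar]$-linear. Since $\sum\ell(\nu_i)D_i=0$, the maps $S$ descend to
$$\mathcal Q=Q\Big/\sum_\ell\nabla_\ell Q,\qquad \mathcal Q^\circ=Q^\circ\Big/\sum_\ell\nabla_\ell Q^\circ .$$

**Step 1. The map $\mathcal Q^\circ\to\mathcal H_1(0)$ is an isomorphism.**

By Lemma 4.5(b), it suffices to show that the corner monomials span $\mathcal Q^\circ$. Filter $Q^\circ$ by the conditions $\bar b\in s\rho+\sigma$. This filtration is finite in each degree and is preserved by $\nabla_\ell$.

By (4.1), the graded piece at a crossing $\eta$ is $y^bR[\hbar][y_i:i\in I]$, where $b$ is a corner. Take $\ell\ne0$ vanishing on $\sigma_I$. Then $\nabla_\ell$ acts on this piece as $\ell(\eta)\hbar$, and $\ell(\eta)\ne0$. Modulo $\hbar$, a general $\nabla_\ell$ acts as $\sum_{i\in I}\ell(\nu_i)y_i$. So the quotient of the graded piece is $Ry^b$, as required.

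**Step 2. The map $\mathcal Q\to\mathcal E$ is onto, its kernel is $R$-torsion, and $\mathbb F\otimes_R\mathcal E$ is free over $\mathbb F[\hbar]$.**

At $\xi=0$, the relative term in Lemma 4.2 is $R[\hbar]\otimes H_K^*(Z)$. The image of $Q$ contains every $S_\beta$, $\beta\in L$, and is stable under $H^*(BG)$. By (T3) it surjects onto the even part of the relative term. With Step 1, this proves surjectivity.

Next we show that $\mathbb F\otimes\mathcal H_1(0)$ is free of finite rank over $\mathbb F[\hbar]$. The ring $B=\mathbb F\otimes Q/\hbar$ is the normal semigroup ring $\mathbb F[\sigma\cap N_1]$. By theorems of Hochster and Danilov–Stanley, $B$ and its interior ideal $B^\circ$ are maximal Cohen–Macaulay $B$-modules of rank one [BH, Theorem 6.3.5]. The same holds with primes.

By (5.2), $X'_j=y_j$. So the equations $X'_\ell=0$ say that $\sum y_j\nu_j'=0$. We examine them on each toric stratum of $\operatorname{Spec}(Q'/\hbar)$.

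- On the stratum of a nonzero proper face there is no solution, since the generators of the face are independent.
- On the open stratum the solutions lie in $\mathfrak k_{\mathbb C}$. Their map to $\operatorname{Spec}R$ is invariant under scaling, so it is not dominant.

Thus the $X'_\ell$, for $\ell$ in a basis, form a homogeneous system of parameters of $B'$. They are therefore a regular sequence on $B'^\circ$. The operators $\nabla'_\ell$ commute, and their Koszul complex modulo $\hbar$ has no higher homology. Hence $\hbar$ is injective on $\mathbb F\otimes\mathcal Q'^\circ$. By Step 1, $\mathbb F\otimes\mathcal H_1(0)$ is free of some finite rank $r$.

Now apply Step 1 without primes. It gives $\dim_{\mathbb F}B^\circ/(X_\ell)B^\circ=r$. So the $X_\ell$ form a system of parameters of $B$. Both $B$ and $B^\circ$ are Cohen–Macaulay of rank one, so also $\dim_{\mathbb F}B/(X_\ell)=r$. By graded Nakayama, $\mathbb F\otimes\mathcal Q$ is generated by $r$ elements over $\mathbb F[\hbar]$.

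On the other hand, $\mathcal H_1(0)$ is even and $H_K^*(Z)$ has Euler characteristic zero. Lemma 4.2 therefore shows that $\mathbb F\otimes\mathcal E$ has rank at least $r$. So the surjection $\mathbb F\otimes\mathcal Q\to\mathbb F\otimes\mathcal E$ is an isomorphism of free modules.

**Step 3. We have $X_i=\theta_iP$, where $P=\sum_jX_j$.**

Since $D_i$ and $D_j$ commute,
$$0=S([\nabla_i,\nabla_j]1)=\hbar\,S(\theta_iX_j-\theta_jX_i).$$
By Step 2, $S(\theta_iX_j-\theta_jX_i)$ is $R$-torsion. It lies in the free $R$-module of Lemma 4.5(a), so $m_ic_{j,m}=m_jc_{i,m}$ for all $m$. Sum over $j$ and use $\operatorname{ht}m=1$.

**Step 4. We have $P=\sum y_i$.**

Call a linear functional $f:\mathcal E\to\mathbb Q$ a *period* if it kills $(\hbar-1)\mathcal E$ and $H^2(BK)\,\mathcal E$.

The space of periods has dimension at most one. Indeed, the $S_b'$ span $\mathcal E$ over $\mathbb Q[\hbar]$, and (5.2) gives
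$$f(S'_{b+e_j})=-b_jf(S'_b).$$
If $f(S_0')=0$, then $f(S'_b)=0$ for $b\ge0$. Raising the negative entries of $b$ to zero gives the same conclusion for every $b$.

Suppose the Newton polytope $\Delta$ of $P$ has a vertex $v\notin\{e_1,\dots,e_d\}$. We construct two independent periods.

Set $\hbar=1$, and let $\operatorname{CT}$ denote the constant term. For any vertex $q$ of $\Delta$, write $P=c_qy^q(1+U_q)$. Expand in series supported in the pointed cone $\Delta_q=\mathbb R_{\ge0}(\Delta-q)$, and put
$$E_0=\log(1+U_q),\qquad E_k=(-1)^{k-1}(k-1)!\,P^{-k}\quad(k\ge1).$$
Define $f_q(y^b)=\operatorname{CT}(y^bE_{\operatorname{ht}b})$. We have $\theta_iE_k=E_{k+1}\theta_iP-\delta_{k,0}\,q_i$ and $\operatorname{CT}\circ\,\theta_i=0$. Therefore
$$f_q(\nabla_iy^b)=q_i\,\delta_{b,0}.$$

Each $e_i$ is a vertex of $\Delta$, and $\Delta_{e_i}\cap\mathfrak k=0$. To see this, use a linear form on $N_{\mathbb R}$ that vanishes on $\nu_i$ and is positive on the rest of $\sigma$. Hence both
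$$\operatorname{CT}\qquad\text{and}\qquad f=f_v-\sum_iv_if_{e_i}$$
kill every $\nabla_iQ$. Since $v-e_i$ is a nonzero element of the pointed cone $\Delta_{e_i}$, we have $f_{e_i}(y^v)=0$. So $f(y^v)=1/c_v\ne0$, whereas $\operatorname{CT}(y^v)=0$ and $\operatorname{CT}(1)=1$. The two functionals are independent.

To show that they descend to $\mathcal E$, it suffices by Step 2 to show that they kill the $R$-torsion of $\mathcal Q$. Consider the $R$-linear map
$$x\longmapsto\sum_{\beta\in L}f(y^{-\beta}x)\,y^\beta .$$
Each $f_{e_i}$ contributes a finite sum, since $\Delta_{e_i}\cap\mathfrak k=0$. The contribution of $f_v$ is supported in finitely many translates of $\Delta_v$. Series with such supports form a domain containing $R$, so the map kills torsion. Taking the coefficient at $\beta=0$ shows that $f$ does too. The same argument applies to $\operatorname{CT}$.

We have found two independent periods, a contradiction. So $\Delta$ is the simplex with vertices $e_1,\dots,e_d$. It has no other lattice points, which proves Proposition 6.1. ∎

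## 7. Proof of Theorem A

Let $m_\chi$ and $m'_\chi$ be the multiplicities of a character $\chi$ of $\hat K$ in $V$ and $V'$. We must show that they agree.

### The case $K\ne1$

For every $g$ of finite order, we now have
$$S_{b+e_i}=(D_i-b_i\hbar)\,S_b,\qquad b\in\Lambda_g,\tag{7.1}$$
as well as (5.2). Localize over $H^*(B(K\times S^1))$. Continuation maps become isomorphisms, so all $S_b$ and $S'_{b'}$ lie in a single line. They are nonzero, by Lemma 4.5(b) and the two recursions.

Fix a primitive $\delta\in L^*$ and $\beta\in L$ with $\delta(\beta)=1$. For a nonzero homogeneous element $x$ of the line, write $T^\beta x=f_x\,x$. Setting $\hbar=1$ makes $f_x$ a rational function on $\mathfrak k$. Consider the finite sum
$$\iota(g,\delta)=\sum_{k\in\mathbb Z}\operatorname{ord}_{\{\delta=k\}}f_x .$$
By (3.1), changing $x$ multiplies $f_x$ by a function of the form $h(u-\beta)/h(u)$. Thus $\iota(g,\delta)$ is independent of $x$.

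Take $x=S_b$. By (7.1),
$$f_x=\pm\prod_{\beta_i>0}\ \prod_{k=0}^{\beta_i-1}(D_i-b_i-k)\ \prod_{\beta_i<0}\ \prod_{k=\beta_i}^{-1}(D_i-b_i-k)^{-1}.$$
Only the indices with $D_i=p\delta$ for an integer $p$ contribute to $\iota$. For these $\beta_i=p$, so $k$ runs through the residues modulo $p$. Exactly one factor vanishes on an integer level of $\delta$ if $b_i\in\mathbb Z$, and none does otherwise. Hence
$$\iota(g,\delta)=\sum_{D_i\in\mathbb Z\delta,\ \chi_i(g)=1}\operatorname{sign}(D_i/\delta).\tag{7.2}$$
Taking $x=S'_{b'}$ gives the same formula with primes.

The characters in (7.2) factor through $\hat K/\ker(\delta:K\to S^1)$ and have finite kernels there. Every element of finite order in this quotient lifts to one in $\hat K$. So the two formulas give an identity between combinations of indicator functions of these kernels.

The Fourier transform of the indicator of $\ker\chi$ is a positive multiple of the indicator of $\mathbb Z\chi$. Indicators of distinct infinite cyclic subgroups are linearly independent: evaluate a relation at a generator of a maximal one. We conclude that
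$$m_\chi-m_{-\chi}=m'_\chi-m'_{-\chi}\qquad\text{for every }\chi.\tag{7.3}$$

Suppose $\chi$ and $-\chi$ both occur in $V$. The vector with those two coordinates equal to $1$ and the rest zero lies in $Z$, so freeness forces $\ker\chi=1$. The same holds for $V'$. Therefore (7.3) gives $m_\chi=m'_\chi$, except possibly when $\hat K=S^1$ and $\pm\chi$ are its two faithful characters. For that pair, $d=d'$ gives $m_\chi+m_{-\chi}=m'_\chi+m'_{-\chi}$, and (7.3) finishes the argument.

### The case $K=1$

Now $M$ and $M'$ are lens spaces, and $\hat K$ is cyclic of some order $r$. Write the weights as units $a_i$ and $a_i'$ modulo $r$. We use two classical results.

- **Franz–de Rham** [Co, §30]. If a diffeomorphism of lens spaces respects the chosen generators of $\pi_1$, then the weights agree up to order and signs.
- **The terminal lemma** [Re, (5.4)]. If $\sum_{i=1}^n\{ka_i/r\}=\sum_{i=1}^n\{ka'_i/r\}$ for every $k$, where braces denote fractional parts, then the $2n$ residues $a_i,-a_i'$ split into pairs with sum zero.

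The first gives $m_\chi+m_{-\chi}=m'_\chi+m'_{-\chi}$.

By Lemma 4.5(b), the lowest nonzero degree of $\mathcal H_g(0)$ is $2\sum b_i$, where $\chi_i(g)=\mathbf e(-b_i)$ and $0<b_i\le1$. Since $\mathcal H_g(0)=\mathcal H'_g(0)$ for every $g$, the hypothesis of the terminal lemma holds. Its conclusion is (7.3). So again $m_\chi=m'_\chi$.

In both cases, a permutation of coordinates gives a $\hat K$-equivariant isomorphism $V\to V'$. Its reduction is the required equivariant contactomorphism. ∎

## 8. Proof of Corollary B

(1) The description by circle reduction is in [BP, §3]. Here $H^2=\mathbb Z$, and the $\chi_i$ are the four weights. For $Y^{p,q}$, with $1\le q<p$ coprime, they are $(p-q,p+q,-p,-p)$. Up to order and overall sign these determine $p$ and $q$.

(2) A toric Sasaki–Einstein manifold is good and has torsion $c_1$. Its cone determines its Reeb vector, as the unique volume minimizer [MSY]. The cone and the Reeb vector determine the metric up to isometry [CFO].

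(3) These singularities are given by good cones with $\sum D_i=0$, and the link of the singularity of $\sigma$ is $M_\sigma$.

(4) By Lerman's classification [Le1], every toric structure on a closed contact manifold of dimension at least five with finite fundamental group comes from a good strictly convex cone. Apply Theorem A.

(5) Normalize $[\omega]=c_1$. The prequantization depends only on the symplectic manifold. Each toric structure identifies it with $M_\sigma$, where $\sigma$ is the cone over the Fano polytope placed at height one.

By Theorem A, the cones of two toric structures are isomorphic. The isomorphism preserves height, and hence the unique interior lattice point at height one. So the Fano polytopes, and their dual moment polytopes, are linearly isomorphic over $\mathbb Z$. Delzant's theorem completes the proof. ∎
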